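\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PP}{\mathrm{P}^1}
\newcommand{\cE}{\mathcal E}
\newcommand{\mm}{\mathsf m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\title{Random matrix products in $\PSL_2(\R)$: the local limit theorem without smoothness or arithmetic assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a symmetric random walk on $G=\PSL_2(\R)$ whose steps generate a dense subgroup, and we study its law at time $n$ on compact subsets of $G$. When the steps have a density, the asymptotics are given by Bougerol's local limit theorem. We prove that this theorem holds for an open and dense set of generating $k$-tuples, for every $k\ge2$, and for all sufficiently small steps of the form $\exp(\pm\varepsilon Y_i)$. No Diophantine condition is imposed. For generators with algebraic entries, of any size, we prove it as soon as the spectral radius of the walk on $G$ exceeds its spectral radius on the abstract group generated. For free generators this inequality is also necessary. The main step shows that a small spectral gap on one range of frequencies propagates to all higher frequencies.
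\end{abstract}

\noindent\textbf{\textit{Keywords:}} Random matrix products, Local limit theorem, Dense subgroups, Stationary measures, Spectral gap

\medskip\noindent\textbf{\textit{MSC2020:}} 60B15, 22E30, 37H15

\tableofcontents

\section{Introduction}

Let $\mu$ be a probability measure on a linear group $G$ and let $L_n$ be a product of $n$ independent matrices of law $\mu$. Two features of $L_n$ are well understood: its norm and its action on projective space. Aoun and Guivarc'h \cite{AG} showed that a simple top Lyapunov exponent suffices to obtain a canonical stationary measure and, under an exponential moment, its H\"older regularity. For recent limit theorems on the norm, see \cite{BM,GQX}. None of these results needs $\mu$ to have a density or algebraic entries.

Much less is known about the law of the matrix $L_n$ itself. Suppose that the support of $\mu$ generates a dense subgroup. The local limit problem asks for an equivalent of $\mathbb P(L_n\in A)$ when $A\subset G$ is bounded. It belongs to the equidistribution questions studied by Guivarc'h \cite{Gu}; see the survey \cite{Br}. It has been solved without smoothness assumptions for Euclidean isometries acting on $\R^d$ \cite{V2} and for nilpotent groups \cite{BB}. For semisimple groups, Bougerol \cite{Bo} solved it in 1981 for measures with a density. To our knowledge, the only finitely supported examples are those of Kogler \cite{Ko}. They are close to the identity and satisfy a strong Diophantine condition.

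We treat symmetric measures on $\PSL_2(\R)$. We obtain the local limit theorem on an open and dense set of finitely supported walks, with no restriction on the size or on the arithmetic nature of the steps. As in \cite{AG}, a measure on projective space governs the answer. Here it satisfies a weighted stationarity equation, and we show that it has a square integrable density.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{s:results} contains the statements, a comparison with earlier work and some examples.
\item Section \ref{s:prelim} gathers preliminaries on frequencies, smoothing and localization.
\item In Section \ref{s:flat} we show that convolution improves the scale at which a measure is evenly spread, and we estimate how fast.
\item In Section \ref{s:gap} we deduce that our gap condition is open (Theorem \ref{t:open}).
\item In Section \ref{s:llt} we construct the weighted stationary measure and derive the local limit theorem from the gap condition (Theorem \ref{t:llt}).
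\item In Section \ref{s:end} we verify the gap condition and obtain Theorems \ref{t:generic}, \ref{t:small} and \ref{t:dioph}.
\end{itemize}

\section{Statement of the results}\label{s:results}

\subsection{The local limit theorem}

Throughout, $G=\PSL_2(\R)$, $K=\mathrm{PSO}(2)$, and $\lambda$ is the left regular representation on $L^2(G)$. We write $|g|$ for the hyperbolic distance from $i$ to $g\cdot i$, and $B_W=\{g:|g|\le W\}$. For a symmetric probability measure $\mu$ on $G$, let $\mu^n$ be its $n$-th convolution power, $\Gamma_\mu$ the group generated by its support, and
$$\sigma=\sigma(\mu)=\|\lambda(\mu)\|.$$
We call $\mu$ \emph{adapted} if it is symmetric and compactly supported and $\Gamma_\mu$ is dense in $G$. We say that $\mu$ \emph{satisfies the local limit theorem} if there is a continuous function $\psi>0$ on $G$ such that
\begin{equation}\tag{LLT}\label{LLT}
\lim_{n\to\infty}\frac{n^{3/2}}{\sigma^n}\int_G f\,d\mu^n=\int_G f(g)\psi(g)\,dg\qquad\text{for every }f\in C_c(G).
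\end{equation}
In particular, the walk conditioned to lie in a given ball then equidistributes there with respect to $\psi\,dg$.

Fix $k\ge2$ and positive weights with $p_1+\dots+p_k=\frac12$. For $\mathbf g\in G^k$ put $\mu_{\mathbf g}=\sum_i p_i(\delta_{g_i}+\delta_{g_i^{-1}})$. Let $\mathcal D_k$ be the set of $\mathbf g$ that generate a dense subgroup. It is open in $G^k$, because elements close enough to $1$ whose logarithms generate the Lie algebra generate a dense subgroup \cite{BrG}. Our main result is the following.

\begin{theo}\label{t:generic}
There is an open and dense subset of $\mathcal D_k$ on which $\mu_{\mathbf g}$ satisfies \eqref{LLT}.
\end{theo}

For small steps in fixed directions there is no exceptional parameter.

\begin{theo}\label{t:small}
Let $Y_1,\dots,Y_k$ generate the Lie algebra of $G$. For every sufficiently small $\varepsilon>0$, the measure $\frac1{2k}\sum_i(\delta_{\exp(\varepsilon Y_i)}+\delta_{\exp(-\varepsilon Y_i)})$ satisfies \eqref{LLT}.
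\end{theo}

When $\mu$ is finitely supported, let $\sigma_\Gamma=\lim\mu^{2n}(\{1\})^{1/2n}$ be its spectral radius on the abstract group $\Gamma_\mu$. One always has $\sigma_\Gamma\le\sigma$, see \eqref{e:mass}. Let $d$ be a left invariant Riemannian distance on $G$. We call $\mu$ \emph{Diophantine} if, for some $c>0$, every product $g\ne1$ of at most $n$ elements of the support satisfies $d(g,1)\ge e^{-cn}$. By Liouville's inequality, this holds when the entries are algebraic.

\begin{theo}\label{t:dioph}
Let $\mu$ be adapted and finitely supported.
\begin{enumerate}
\item[a)] If $\mu$ is Diophantine and $\sigma_\Gamma<\sigma$, then $\mu$ satisfies \eqref{LLT}.
\item[b)] If $\mu=\mu_{\mathbf g}$, where $\mathbf g$ generates $\Gamma_\mu$ freely, then \eqref{LLT} implies $\sigma_\Gamma<\sigma$.
\end{enumerate}
\end{theo}

\begin{rem}
\begin{enumerate}
\item The closest earlier work is \cite{Ko}. Kogler reduces the local limit theorem on $G/K$ to the quasi-compactness of an operator on the boundary. He verifies quasi-compactness for Diophantine measures near the identity, building on \cite{Bou,BISG}. His results cover other simple groups and include error terms, which ours do not. On the other hand, Theorem \ref{t:dioph} replaces closeness to the identity by a condition that is sharp for free generators. Theorems \ref{t:generic} and \ref{t:small} allow arbitrarily Liouville entries, and we neither prove nor use quasi-compactness for them.
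\item We do not prove that the open set of Theorem \ref{t:generic} has full measure in $\mathcal D_k$, nor do we decide whether $\sigma_\Gamma=\sigma$ can occur on $\mathcal D_k$. Example 3 below shows that some adapted measures, of infinite support, do not satisfy \eqref{LLT}.
\end{enumerate}
\end{rem}

\subsection{The gap condition and the weighted stationary measure}

Fix a basis $X_1,X_2,X_3$ of the Lie algebra consisting of nilpotent elements. In any unitary representation of $G$, put
$$\Lambda=\big(9-X_1^2-X_2^2-X_3^2\big)^{1/2},\qquad \Theta=\log\Lambda\ge1,\qquad \Pi_I=\mathbf 1_I(\Theta),\qquad\Pi_j=\Pi_{[j,j+1)}.$$
Here $I$ is an interval and $j\ge1$ an integer. Thus $\Pi_j$ selects the frequencies of order $e^j$. In the regular representation, set
$$\gamma_\mu(j)=1-\sigma^{-1}\big\|\Pi_{[j/2,2j]}\,\lambda(\mu)\,\Pi_{[j/2,2j]}\big\|\in[0,1].$$
The \emph{gap condition} is
\begin{equation}\tag{G}\label{G}
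j^2\gamma_\mu(j)\longrightarrow+\infty\qquad(j\to\infty).
\end{equation}
A family of symmetric probability measures is called \emph{bounded} if $\int e^{k|g|}d\mu(g)$ is bounded on it for every $k$. Although \eqref{G} concerns all frequencies, it can be checked on a finite range.

\begin{theo}\label{t:open}
Let $\mathcal B$ be a bounded family. There is a constant $C_0$ such that $\mu\in\mathcal B$ satisfies \eqref{G} as soon as, for a single $R\ge C_0$,
$$\gamma_\mu(j)\ge C_0R^{-2}\qquad\text{for all integers }j\in[R/C_0,R].$$
Consequently \eqref{G} defines an open subset of $\mathcal B$ for the weak topology.
\end{theo}

Let $d\eta$ be the $K$-invariant probability measure on the projective line $\PP$, and let $e^{b(g,\cdot)}$ be the density of its image under $g$. The principal series acts on $L^2(\PP)$ by
$$\pi_t(g)v(\eta)=e^{(\frac12+it)b(g,\eta)}\,v(g^{-1}\eta),\qquad t\ge0.$$

\begin{theo}\label{t:llt}
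Let $\mu$ be adapted, and suppose that $\mu^m$ satisfies \eqref{G} for some odd $m$. Then:
\begin{enumerate}
\item[a)] There is a unique unit vector $\phi\ge0$ in $L^2(\PP)$ with $\pi_0(\mu)\phi=\sigma\phi$, and $\phi>0$ almost everywhere.
\item[b)] The measure $\mu$ satisfies \eqref{LLT}, with $\psi(g)$ proportional to $\langle\pi_0(g)\phi,\phi\rangle$.
\end{enumerate}
\end{theo}

The equation in a) says that $\phi\,d\eta$ is stationary with a weight: for continuous $f$,
$$\iint f(g[x])\,\frac{\|x\|}{\|gx\|}\,\phi([x])\,d\mu(g)\,d[x]=\sigma\int f\phi\,d\eta .$$

\begin{rem}\label{r:ideas}
The exponent $2$ in \eqref{G} has the following origin. Confining the walk to $B_W$ lowers the spectral radius by $O(W^{-2})$, and an element of $B_W$ moves $\Theta$ by $O(W)$. So one can work at frequency $e^j$ as in a compact group, provided that the gap there is much larger than $j^{-2}$.

For compact groups, Varj\'u \cite{V1} propagates gaps to high frequencies by an induction on scales, using the multiplicity argument of Sarnak and Xue \cite{SX}. We borrow this idea. For $\mathrm{SU}(2)$ it gives a gap of order $j^{-2}$, which would just fail here. Proposition \ref{p:mix} improves the multiplicity argument, and the resulting margin is the inequality $5^3+6^3<7^3$.
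\end{rem}

\subsection{Guiding examples}

We write $\Xi(g)=\langle\pi_0(g)1,1\rangle$, and we recall Herz's identity $\sigma=\|\pi_0(\mu)\|$. We also recall that a symmetric nearest neighbour walk on a non-abelian free group satisfies \cite{GW}
\begin{equation}\label{e:free}
\mu^{2n}(\{1\})\sim c\,\sigma_\Gamma^{2n}n^{-3/2},\qquad c>0 .
\end{equation}

\begin{enumerate}
\item \textbf{Explicit generators.} By Theorem \ref{t:small}, the simple random walk on
$$\begin{pmatrix}1&\pm\varepsilon\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\ \pm\varepsilon&1\end{pmatrix}$$
satisfies \eqref{LLT} for every small real $\varepsilon>0$. By Theorem \ref{t:dioph}, so does the simple random walk on $k$ free algebraic generators of a dense subgroup whenever $\int\Xi\,d\mu>\sqrt{2k-1}/k$.

\item \textbf{Discretizations.} If $\mu$ has a density, then $\gamma_\mu(j)\to1$. Indeed $\|\lambda(f)\Pi_{[j/2,\infty)}\|\to0$ for $f\in C_c^\infty(G)$, hence for $f\in L^1(G)$. So among the adapted measures on a given ball, \eqref{LLT} holds on a weak neighbourhood of those with a density.

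\item \textbf{A measure without local limit theorem.} Let $\mu_0$ be the simple random walk on a Schottky group $\Gamma_0$ whose generators are so large that $\sum_{g\in\Gamma_0}\Xi(g)<\infty$. Let $\sigma_0$ be its spectral radius, and let $\mu=(1-\varepsilon)\mu_0+\varepsilon\,m_K$, where $m_K$ is the Haar measure of $K$. This measure is adapted. By \eqref{e:free} and Cauchy--Schwarz, $\sup_g\mu_0^n(\{g\})\le C\sigma_0^nn^{-3/2}$. Therefore $\sum_n\sigma_0^{-n}\langle\pi_0(\mu_0)^n1,1\rangle<\infty$, which gives
$$\langle\pi_0(m_K)v,v\rangle=|\langle v,1\rangle|^2\le C\langle(\sigma_0-\pi_0(\mu_0))v,v\rangle .$$
For small $\varepsilon$ we get $\sigma\le(1-\varepsilon)\sigma_0$. Then $\mu^{2n}(\{1\})\ge c\,\sigma^{2n}n^{-3/2}$, and \eqref{LLT} fails.
\end{enumerate}

\section{Preliminaries}\label{s:prelim}

Until the end of Section \ref{s:gap}, $\mu$ ranges over a fixed bounded family, and constants are uniform over this family. We put $M=\sigma^{-1}\lambda(\mu)$, a self-adjoint operator of norm one. Pairing $\lambda(\mu^n)\mathbf 1_{B_1}$ with $\mathbf 1_{B_{W+1}}$ gives
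\begin{equation}\label{e:mass}
\mu^n(B_W)\le Ce^{W/2}\sigma^n .
\end{equation}
With $n=1$, this shows that $\sigma$ is bounded below on the family.

\subsection{Frequencies}

In a unitary representation $\pi$, let $\|v\|_k=\|\Lambda^kv\|$ for $k\in\mathbb Z$. For $k\ge0$ this norm is equivalent to $\sum_{|\alpha|\le k}\|X^\alpha v\|$, uniformly in $\pi$ \cite{Ne}. Since $\|\mathrm{Ad}\,g\|\le Ce^{|g|}$, the operators $\pi(g)^{\pm1}$ have norm at most $C_ke^{k|g|}$ for $\|\cdot\|_k$. Hence
\begin{equation}\label{e:block}
\|\Pi_i\pi(g)\Pi_j\|\le C_k\,e^{k(|g|-|i-j|)}\qquad(k\in\N).
\end{equation}
In the regular representation, the $X_i$ act by right invariant vector fields, so $\Lambda$ commutes with right translations.

We use the Plancherel theorem for $G$ \cite{Kn}. The irreducible tempered representations are the $\pi_t$, $t\ge0$, and the discrete series, which embed in $L^2(G)$. In each of them $\Lambda^{-1}$ is compact. One has
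$$f(1)=\int\tr\pi(f)\,d\pi\qquad(f\in C_c^\infty(G)),$$
and on the principal series $d\pi$ has a continuous density, equivalent to $c_0t^2$ as $t\to0$.

\subsection{Smoothing of measures}

Let $U_R=\exp\{\sum x_iX_i:|x|\le e^{-R}\}$ for $R\ge0$. We may assume the $X_i$ so short that $\exp$ is a chart on a neighbourhood of the closed unit ball. Let $P_R$ be the uniform probability density on $U_R$. For a finite complex measure $\nu$, put
$$N_R(\nu)=\big\|P_R*|\nu|\big\|_{L^2(G)} .$$
Then $N_R(\nu)\le Ce^{3R/2}|\nu|(G)$. If $\nu$ is supported in $B_W$, then $|\nu|(G)\le Ce^{W/2}N_R(\nu)$. Since $\|\nu\|_{-2}<\infty$, each $\Pi_j\nu$ belongs to $L^2(G)$.

\begin{lemma}\label{l:smooth}
Let $\nu$ be a finite positive measure. Then:
\begin{enumerate}
\item[a)] $N_{R'}(\nu)\le Ce^{\frac32(R'-R)^+}N_R(\nu)$ for all $R,R'\ge0$;
\item[b)] $\|\Pi_j\nu\|\le CN_j(\nu)$;
\item[c)] $N_R(\nu)\le C\sum_{j\le R}\|\Pi_j\nu\|$ for $R\ge C$.
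\end{enumerate}
\end{lemma}

\begin{proof}
For a cover of $G$ by sets $U_Rg_l$ with bounded multiplicity,
\begin{equation}\label{e:cells}
N_R(\nu)^2\asymp e^{3R}\sum_l\nu(U_Rg_l)^2 .
\end{equation}
Comparing two such covers gives a).

Let $h_s$ be the heat kernel of $\sum X_i^2$ and let $\delta=e^{-R}$. The near-diagonal lower bound and the parabolic Harnack inequality give $cP_R\le h_{\delta^2}\le Ch_{2\delta^2}*P_R$. Thus $N_R(\nu)\asymp\|e^{-\delta^2\Lambda^2}\nu\|$. This yields b), and also
$$N_{R'}(\nu)\le C\sum_j\exp\big(-e^{2(j-R')}\big)\|\Pi_j\nu\| .$$
By a) and b), the terms with $j>R'+C'$ contribute at most $\frac12N_{R'}(\nu)$ if $C'$ is large. Taking $R'=R-C'$ and using a) once more, we obtain c).
\end{proof}

\subsection{Localization}

Let $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$, let $n_x$ be the upper unipotent matrix with entry $x$, and let $S=\{a_tn_x\}$. Then $G=KS$ and
\begin{equation}\label{e:S}
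a_{t'}n_{x'}\,a_tn_x=a_{t+t'}\,n_{x+e^{-t}x'} .
\end{equation}
So $dy=dt\,dx$ is a left Haar measure on $S$. The next lemma is a form of the IMS localization formula for Schr\"odinger operators.

\begin{lemma}\label{l:loc}
Let $W\ge2$ and $F\in L^2(G)$. There are functions $F_y$, $y\in S$, supported in $B_{3W}$, such that
$$\int\|F_y\|^2dy=\|F\|^2,\qquad\int\|F_y\|_{\pm1}^2dy\le C\|F\|_{\pm1}^2,$$
$$\Big|\langle MF,F\rangle-\int\langle MF_y,F_y\rangle\,dy\Big|\le CW^{-2}\|F\|^2 .$$
\end{lemma}

\begin{proof}
Take $\zeta_0\ge0$ in $C_c^\infty((1,2))$ with $\int\zeta_0^2=1$. Put
$$\zeta(ka_tn_x)=W^{-1/2}\zeta_0(t/W)\zeta_0(x),\qquad F_y(g)=\zeta(g)F(gy^{-1}).$$
The function $\zeta$ is supported in $B_{3W}$, and $\int\zeta(gy)^2dy=1$ for every $g$. This gives the first identity.

Let $g=ks$ and $h\in G$. Write $hk=k'a_{t'}n_{x'}$, so that $|t'|,|x'|\le\sinh|h|$. By \eqref{e:S} and the left invariance of $dy$,
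\begin{equation}\label{e:folner}
\int|\zeta(hgy)-\zeta(gy)|^2dy\le CW^{-2}\sinh^2|h| .
\end{equation}
The difference in the last assertion equals
$$\frac1{2\sigma}\iint\Big(\int|\zeta(hgy)-\zeta(gy)|^2dy\Big)F(hg)\overline{F(g)}\,dg\,d\mu(h),$$
so that assertion follows from \eqref{e:folner}.

Letting $h\to1$ in \eqref{e:folner} gives $\int|X_i\zeta(gy)|^2dy\le C$. By the Leibniz rule and Cauchy--Schwarz, the map $F\mapsto(F_y)$ and its adjoint are both bounded for $\|\cdot\|_1$. By duality, the map is also bounded for $\|\cdot\|_{-1}$.
\end{proof}

\section{Convolution of evenly spread measures}\label{s:flat}

\subsection{A mixing inequality}

\begin{prop}\label{p:mix}
For every complex measure $\nu$ supported in $B_W$, every $R\ge0$ and every $j\ge1$,
$$\|\Pi_j\lambda(\nu)\|\le Ce^{CW}\,e^{(j-R)^+-j/2}\,N_R(\nu).$$
\end{prop}

The case $R=j$ plays the role of the multiplicity bound of \cite{SX}. Combined with Lemma \ref{l:smooth} a), it would only give $\frac32(j-R)^+$ in the exponent. We save one dimension out of three because matrix coefficients are eigenfunctions of the Casimir operator, as in the classical sup-norm bound for Laplace eigenfunctions.

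\begin{proof}
By Lemma \ref{l:smooth} a) we may assume $R\le j$. By the trivial bound $|\nu|(G)$, we may also assume that $j\le2R$ and that $R$ is large. Put $r=e^j$ and $\delta=e^{-R}$, so that
$$r^{-1}\le\delta\le r^{-1/2}.$$
It suffices to treat an irreducible tempered representation $\pi$. Let $v,w$ be unit vectors with $\Pi_jv=v$. For any vector $u$, write $\varphi_u(g)=\langle\pi(g)u,w\rangle$.

\medskip\noindent\textbf{Step 1: a mean square bound.} We show that, for smooth $u$,
\begin{equation}\label{e:schur}
\int_{B_{W+1}}|\varphi_u|^2dg\le Ce^{CW}\|u\|_{-1}\|u\| .
\end{equation}
Let $X$ generate $(n_x)$. This one-parameter group has no fixed vector in $\pi$ and is dilated by $(a_t)$. So each vector $z$ has a spectral density $p_z$ for it, and $p_{\pi(a_t)z}(\xi)=e^tp_z(e^t\xi)$. In the coordinates $y=n_xa_t$ we have $dy=e^{-t}dx\,dt$. Plancherel's theorem in $x$ and Cauchy--Schwarz give, for any unit vector $w'$,
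$$\int_S|\langle\pi(y)Xz,w'\rangle|^2dy\le C\iint p_{Xz}(e^t\xi)\,p_{w'}(\xi)\,d\xi\,dt\le C\int|\xi|\,p_z(\xi)\,d\xi\le C\|z\|\|Xz\| .$$
On $B_{W+1}$ we have $dg\le Ce^{CW}dk\,dy$ for $g=ky$. Hence
$$\int_{B_{W+1}}|\varphi_{Xz}|^2dg\le Ce^{CW}\|z\|\|Xz\|.$$
The same holds for each $X_i$, which is conjugate under $K$ to a multiple of $X$. Now write $u=9\Lambda^{-2}u-\sum_iX_iz_i$ with $z_i=X_i\Lambda^{-2}u$. Since $\|z_i\|\le C\|u\|_{-1}$ and $\|X_iz_i\|\le C\|u\|$, we obtain \eqref{e:schur}.

Put $\Phi=\sum_{|\alpha|\le2}r^{-2|\alpha|}|\varphi_{X^\alpha v}|^2$. By \eqref{e:schur},
\begin{equation}\label{e:Phi}
\int_{B_{W+1}}\Phi\,dg\le Ce^{CW}r^{-1}.
\end{equation}

\noindent\textbf{Step 2: a pointwise bound.} We show that
\begin{equation}\label{e:sup}
|\varphi_v(g)|^2\le Cr^2\delta^{-1}a^2,\qquad\text{where }a^2=\int_{gU_R}\Phi .
\end{equation}
On the Lie algebra, let $f(x)=\chi(x/\delta)\varphi_v(g\exp x)$. Here $\chi$ is a fixed smooth function supported in the unit ball, with $\chi(0)=1$. As $\delta^{-1}\le r$, we have $\|\partial^\alpha f\|_{L^2}\le Cr^{|\alpha|}a$ for $|\alpha|\le2$.

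The Casimir operator multiplies $\varphi_v$ by a real scalar $c$. In our chart it has the form $q(\partial)+O(|x|)\partial^2+O(1)\partial$, where $q(\xi)=\xi_1^2+\xi_2^2-\xi_3^2$ in suitable linear coordinates. Taking into account the derivatives of the cutoff,
$$\|(q(\partial)-c)f\|_{L^2}\le C\big(\delta r^2+r+r\delta^{-1}+\delta^{-2}\big)a\le Cr\delta^{-1}a .$$
Therefore $\|h\widehat f\,\|_{L^2}\le Ca$, where $h(\xi)=1+r^{-2}|\xi|^2+\delta r^{-1}|q(\xi)+c|$. We have
$$h(\xi)^{-2}\le\big(1+r^{-2}\xi_3^2\big)^{-3/4}\big(1+\delta r^{-1}|q(\xi)+c|\big)^{-5/4}.$$
Integrate first in $(\xi_1,\xi_2)$, using polar coordinates, and then in $\xi_3$. This gives $\int h^{-2}\le Cr^2\delta^{-1}$, uniformly in $c$. Fourier inversion at $0$ and Cauchy--Schwarz yield \eqref{e:sup}.

\medskip\noindent\textbf{Step 3: conclusion.} Cover $B_W$ by sets $g_lU_R$, with $g_l\in B_W$, such that the sets $g_lU_R^2\subset B_{W+1}$ have bounded multiplicity. By \eqref{e:cells}, \eqref{e:Phi} and \eqref{e:sup},
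$$|\langle v,\pi(\nu)w\rangle|\le\sum_l|\nu|(U_Rg_l^{-1})\sup_{g_lU_R}|\varphi_v|\le C\delta^{3/2}N_R(\nu)\,\big(e^{CW}r\delta^{-1}\big)^{1/2}.$$
Since $\delta r^{1/2}=e^{j-R-j/2}$, the proposition follows.
\end{proof}

\subsection{Passing to smaller scales}

In the rest of this section and in the next one, $R$ tends to infinity along a sequence. All measures, including $\mu$, may depend on $R$. Given a fixed $x>0$, we say that a positive measure $\nu$ is \emph{flat at level $x$} if
$$\operatorname{Supp}\nu\subset B_{o(R)}\qquad\text{and}\qquad N_{xR}(\nu)\le e^{o(R)} .$$
Such a measure has mass at most $e^{o(R)}$ and is flat at all lower levels.

\begin{lemma}\label{l:567}
If $\nu_1$ is flat at level $\frac67x$ and $\nu_2$ is flat at level $\frac57x$, then $\nu_2*\nu_1$ is flat at level $x$.
\end{lemma}

\begin{proof}
Fix $\tau>0$, let $j\le xR$, and write $\Pi_j(\nu_2*\nu_1)=\sum_i\Pi_j\lambda(\nu_2)\Pi_i\nu_1$. By \eqref{e:block}, the $i$-th term has norm at most $C_ke^{o(R)-k|i-j|+3i/2}$. Taking $k\ge2+2x/\tau$, we see that the terms with $i>j+\tau R$ contribute at most $e^{o(R)}$.

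By Proposition \ref{p:mix} and Lemma \ref{l:smooth}, each of the other terms has norm at most $e^{2\tau R+o(R)+\ell(j)}$, where
$$\ell(j)=\big(j-\tfrac57xR\big)^+-\tfrac12j+\tfrac32\big(j-\tfrac67xR\big)^+ .$$
The function $\ell$ is convex and vanishes at $0$ and at $xR$, so $\ell(j)\le0$. As $\tau$ is arbitrary, Lemma \ref{l:smooth} c) ends the proof.
\end{proof}

Define $\beta$ by $(5/7)^\beta+(6/7)^\beta=1$. Since $5^3+6^3=341<343=7^3$, we have
$$1<\beta<3 .$$

\begin{cor}\label{c:power}
If $\nu$ is flat at level $1$ and $x\ge\frac57$, then $\nu^D$ is flat at level $x$ for some positive integer $D\le(7x/5)^\beta$.
\end{cor}

\begin{proof}
For $x\le1$ take $D=1$. For $x>1$, add the integers obtained for $\frac67x$ and $\frac57x$ and apply Lemma \ref{l:567}. This recursion ends after finitely many steps.
\end{proof}

\section{Openness of the gap condition}\label{s:gap}

In this section we prove Theorem \ref{t:open}. We pass from a gap to flatness, apply Corollary \ref{c:power}, and pass back to a gap at higher frequencies.

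\subsection{The confined walk}

Restrict $\sigma^{-n}\mu^{\otimes n}$ to the sequences $(g_1,\dots,g_n)$ such that $g_l\cdots g_k\in B_W$ for all $k\le l$. Let $\nu_{n,W}$ be the image of this restriction under the product map $g_n\cdots g_1$. Clearly $\nu_{Dn,W}\le\nu_{n,W}^D$.

Let $\chi=\chi_W$ be a smooth function with $\mathbf 1_{B_W}\le\chi\le\mathbf 1_{B_{W+1}}$, whose left invariant derivatives of each order are bounded independently of $W$. The operator $T_W=\chi M\chi$ is a self-adjoint contraction.

\begin{lemma}\label{l:prop}
If $Z$ is one of $T_W^n$, $\chi T_W^n$, $M\chi T_W^n$, then for every $k\in\N$,
$$\|\Pi_iZ\Pi_j\|\le C_k\big((n+1)e^{CW-|i-j|}\big)^k .$$
\end{lemma}

\begin{proof}
Left invariant vector fields commute with $M$, and $\|M\|=1$. Consider the Sobolev norm of order $k$ built from these fields. By the Leibniz rule, a product of $O(n+1)$ factors $M$ and $\chi$ increases it by a factor at most $C_k(n+1)^k$. On functions supported in $B_{W+1}$, this norm and $\|\cdot\|_k$ agree up to a factor $C_ke^{CkW}$. The same factor bounds the norms of $\chi$ and of $M$ for $\|\cdot\|_k$. So $Z$ and $Z^*$ have norm at most $C_k((n+1)e^{CW})^k$ for $\|\cdot\|_k$, which implies the claim.
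\end{proof}

\begin{lemma}[From a gap to flatness]\label{l:gapflat}
Let $R_0=o(R)$, $W=o(R)$ and $R^{-2}\le\epsilon\le1$. Suppose that $\gamma_\mu(j)\ge\epsilon$ for all integers $j\in[R_0,R]$. Then $\nu_{n,W}$ is flat at level $1$ for $n=\lceil2R/\epsilon\rceil$.
\end{lemma}

\begin{proof}
Write $T=T_W$ and fix a small $\tau>0$. Let $\tau R\le j\le R$ and $I=[j/2,2j]$, and let $F$ be a unit vector in the range of $\Pi_j$. Apply Lemma \ref{l:prop} with $k$ large in terms of $\tau$. For $R$ large and all $m\le n$, the vectors $(1-\Pi_I)\chi T^mF$ and $(1-\Pi_I)M\chi T^mF$ then have norm at most $e^{-3R}$. Hence
$$\|T^{m+1}F\|\le\|M\chi T^mF\|\le(1-\epsilon)\|T^mF\|+2e^{-3R}.$$
It follows that $\|\Pi_jT^n\|=\|T^n\Pi_j\|\le2e^{-2R}$ for $\tau R\le j\le R$.

Now $\nu_{n,W}\le T^n\delta_1$ and $\|\Pi_i\delta_1\|\le Ce^{3i/2}$. For any $j\le R$, write $\Pi_jT^n\delta_1=\sum_i\Pi_jT^n\Pi_i\delta_1$. By Lemma \ref{l:prop}, the terms with $i>j+\tau R$ contribute $O(1)$. So
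$$\|\Pi_jT^n\delta_1\|\le C+C\|\Pi_jT^n\|\,e^{\frac32(j+\tau R)}\le Ce^{3\tau R},$$
where we used $\|T\|\le1$ when $j<\tau R$. We conclude by Lemma \ref{l:smooth} c).
\end{proof}

\begin{lemma}[Back to a gap]\label{l:flatgap}
Fix $\theta>0$. Let $j\to\infty$, with $n\le j^4$, $W\to\infty$ and $W=o(j)$, and put $J=[j/4,3j]$. Suppose that $\|\Pi_J\lambda(\nu')\|\le e^{-\theta j}$ for every complex measure $\nu'$ with $|\nu'|\le\nu_{n,7W}$. Then, for $j$ large,
$$\gamma_\mu(j)\ge1-e^{-\theta j/2n}-CW^{-2}.$$
\end{lemma}

\begin{proof}
Let $T=T_{3W}$ and $\chi=\chi_{3W}$. For $\mathbf h=(g_1,\dots,g_n)$, put
$$a_{\mathbf h}(x)=\chi(x)\,\chi(g_1x)^2\cdots\chi(g_{n-1}\cdots g_1x)^2\,\chi(g_n\cdots g_1x).$$
Then
$$T^nF=\sigma^{-n}\int\lambda(g_n\cdots g_1)(a_{\mathbf h}F)\,d\mu^{\otimes n}(\mathbf h).$$
The function $a_{\mathbf h}$ is supported in $B_{3W+1}$, and its left invariant derivatives of order at most $4$ are $O(n^4)$. It vanishes identically unless all the products $g_l\cdots g_k$ lie in $B_{7W}$.

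Use a partition of unity by $e^{o(j)}$ left translates of a fixed chart, and expand in Fourier series in each chart. This gives $a_{\mathbf h}=\sum_lc_l(\mathbf h)u_l$, where $|u_l|\le1$, the $c_l(\mathbf h)$ are linear in $a_{\mathbf h}$, and $\sum_l\sup|c_l|\le e^{o(j)}$. Thus $T^nF=\sum_l\lambda(\nu_l)(u_lF)$ with $|\nu_l|\le(\sup|c_l|)\,\nu_{n,7W}$. By the hypothesis,
$$\|\Pi_JT^n\|\le e^{-\theta j+o(j)} .$$
Let $E$ be the spectral projection of $|T|$ for $[e^{-\theta j/2n},1]$. Then $\|\Pi_JE\|\le e^{-\theta j/3}$ for $j$ large.

Let $F$ be a unit vector in the range of $\Pi_{[j/2,2j]}$, and let $F_y$ be given by Lemma \ref{l:loc}. The bounds for $\|\cdot\|_{\pm1}$ give $\int\|(1-\Pi_J)F_y\|^2dy\le Ce^{-j/2}$. Therefore $\int\|EF_y\|^2dy\le W^{-2}$ for $j$ large. Since $\chi F_y=F_y$,
$$|\langle MF_y,F_y\rangle|=|\langle TF_y,F_y\rangle|\le e^{-\theta j/2n}\|F_y\|^2+\|EF_y\|^2 .$$
Integrating in $y$ gives $|\langle MF,F\rangle|\le e^{-\theta j/2n}+CW^{-2}$, as desired.
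\end{proof}

\subsection{Proof of Theorem \ref{t:open}}

\noindent\textbf{Step 1: one step of the induction.} We show that there are $A>2$ and $C_0$ with the following property. If $R\ge C_0$, $\epsilon\ge C_0R^{-2}$ and $\gamma_\mu(j)\ge\epsilon$ for the integers $j\in[R/C_0,R]$, then
$$\gamma_\mu(j)\ge2A^{-2}\epsilon\qquad\text{for the integers }j\in[R,AR].$$

Fix $A$ and suppose that no $C_0$ works. We get a sequence of counterexamples $(\mu,R,\epsilon,j)$ with $C_0\to\infty$, and we may assume $j/R\to x\in[1,A]$. As $\epsilon R^2\to\infty$, we can choose $W=o(R)$ with $\epsilon W^2\to\infty$.

By Lemma \ref{l:gapflat}, $\nu_{n,7W}$ is flat at level $1$ for some $n\le3R/\epsilon$. By Corollary \ref{c:power}, $\nu_{Dn,7W}$ is flat at level $4x$ for some $D\le(6x)^\beta$. Proposition \ref{p:mix} then gives
$$\|\Pi_{[j/4,3j]}\lambda(\nu')\|\le e^{-j/8+o(R)}\qquad\text{whenever }|\nu'|\le\nu_{Dn,7W}.$$
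So Lemma \ref{l:flatgap} applies with $\theta=\frac1{10}$ and with $Dn$ in place of $n$. For $R$ large it yields
$$\gamma_\mu(j)\ge1-e^{-j/20Dn}-o(\epsilon)\ge c\,x^{1-\beta}\epsilon\ge c\,A^{1-\beta}\epsilon ,$$
where $c>0$ is absolute. Since $\beta<3$, we can choose $A$ so that $cA^{3-\beta}>2$. This is a contradiction.

\medskip\noindent\textbf{Step 2: iteration.} If the hypothesis of Step 1 holds for $(R,\epsilon)$, then it holds for $(AR,2A^{-2}\epsilon)$. By induction,
$$j^2\gamma_\mu(j)\ge2^{m+1}A^{-2}\epsilon R^2\qquad\text{for }A^mR\le j\le A^{m+1}R .$$
This proves \eqref{G}.

\medskip\noindent\textbf{Step 3: openness.} For a bounded interval $I$, the map $g\mapsto\lambda(g)\Pi_I$ is bounded and norm continuous. So $\mu\mapsto\lambda(\mu)\Pi_I$ is continuous from the weak topology to the norm topology. Moreover $\sigma(\mu)$ is lower semicontinuous, being a supremum of continuous functions. Hence each $\gamma_\mu(j)$ is lower semicontinuous in $\mu$.

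If $\mu$ satisfies \eqref{G}, choose $R\ge C_0$ such that $\gamma_\mu(j)>C_0R^{-2}$ for all integers $j\in[R/C_0,R]$. These finitely many inequalities persist near $\mu$. \qed

\section{The weighted stationary measure and the local limit theorem}\label{s:llt}

We now prove Theorem \ref{t:llt}. The measure $\mu$ is fixed, and constants may depend on it. In a tempered representation $\pi$ we write
$$M=\sigma^{-1}\pi(\mu),\qquad H^\pm=1\mp M\ge0,\qquad\cE^\pm(v)=\langle H^\pm v,v\rangle .$$
We omit the sign in statements valid for both signs. Condition \eqref{G} does not isolate $1$ in the spectrum of $M$, so we replace perturbation theory by weighted inequalities. For a bounded real sequence $w=(w_j)$, we put $wv=\sum w_j\Pi_jv$.

\subsection{Weighted inequalities}

\begin{lemma}\label{l:hardy}
There is a continuous function $\omega\ge1$, tending to infinity, such that in every tempered representation
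\begin{equation}\label{e:hardy}
\|\omega(\Theta)\Theta^{-1}v\|^2\le C\big(\cE(v)+\|\Lambda^{-1}v\|^2\big).
\end{equation}
Moreover, for $w_j=\min(j,N)^{k+1}$ and uniformly in $N$,
\begin{equation}\label{e:agmon}
\re\langle Hv,w^2v\rangle\ge\|\Theta^{-1}wv\|^2-C_k\|v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For any bounded real sequence $w$,
\begin{equation}\label{e:ims}
\re\langle Hv,w^2v\rangle-\cE(wv)=\tfrac12\sum_{i,j}(w_i-w_j)^2\langle H\Pi_jv,\Pi_iv\rangle .
\end{equation}
By \eqref{e:block}, $\|\Pi_iH\Pi_j\|\le Ce^{-|i-j|}$.

For odd $m$ one has $1\mp M^m\le m(1\mp M)$. So, to prove \eqref{e:hardy}, we may assume that $\mu$ itself satisfies \eqref{G}. Choose sequences $f_l$, $l\ge0$, with $f_l$ supported in $(2^{l-1},2^{l+1})$, such that
$$\sum_lf_l^2=1,\qquad\sum_l(f_l(i)-f_l(j))^2\le C(\log i-\log j)^2 .$$
Sum \eqref{e:ims} over $w=f_l$, and use $|\log i-\log j|\le(1+|i-j|)^2/\sqrt{ij}$. In $L^2(G)$ this gives
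$$\cE(v)\ge\sum_l\gamma_\mu(2^l)\|f_lv\|^2-C\|\Theta^{-1}v\|^2 .$$
By \eqref{G}, inequality \eqref{e:hardy} holds in $L^2(G)$ for a suitable $\omega$, which we may take with $\omega(x)\le\sqrt x$. Continuous functions of $\Lambda$ that vanish at infinity belong to the reduced $C^*$-algebra of $G$, since the heat kernel is integrable, and $\mu$ is a multiplier of this algebra. So \eqref{e:hardy} holds in every tempered representation.

For $w_j=\min(j,N)^{k+1}$ we have $(w_i-w_j)^2\le C_k(1+|i-j|)^{C_k}w_iw_j/ij$. So the right side of \eqref{e:ims} is $O_k(\|\Theta^{-1}wv\|^2)$. Apply \eqref{e:hardy} to $wv$. Since $\omega\to\infty$, the error terms are absorbed outside a bounded range of frequencies, and \eqref{e:agmon} follows.
\end{proof}

For an irreducible tempered $\pi$, put
$$\kappa^\pm(\pi)=\min\Big(1,\ \inf_{v\ne0}\frac{\cE^\pm(v)}{\|\Lambda^{-1}v\|^2}\Big).$$

\begin{lemma}\label{l:kappa}
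Let $\kappa=\kappa(\pi)$. The following hold for every $k\ge1$, uniformly in $\pi$.
\begin{enumerate}
\item[a)] If $\kappa<1$, there is a unit vector $v$, independent of $k$, with $\cE(v)\le\kappa$ and $\|\Theta^kv\|\le C_k$.
\item[b)] For all $s\ge0$, one has $\|e^{-sH}v\|^2\le C_k(1+\kappa s)^{-k}\|\Theta^{k+1}v\|^2$.
\end{enumerate}
Suppose that a unit vector $\phi\in\ker H$ lies in the domain of every $\Theta^k$. Then a) and b) also hold on $\phi^\perp$, with the infimum defining $\kappa$ taken over $\phi^\perp$ and with constants depending on $\phi$.
\end{lemma}

\begin{proof}
a) For small $s>0$, the infimum $\kappa_s$ of $(\cE(v)+s\|v\|^2)/\|\Lambda^{-1}v\|^2$ is less than $1$. It is attained at a unit vector $v$, because $\Lambda^{-1}$ is compact. Then
$$(H+s)v=\kappa_s\Lambda^{-2}v .$$
Pair this equation with $w^2v$. The operator $\Lambda^{-2}w^2$ is bounded uniformly in $N$, so \eqref{e:agmon} gives $\|\Theta^kv\|\le C_k$ when $N\to\infty$. Also $\cE(v)\le\kappa_s$. As $\Theta^{-1}$ is compact, we can let $s\to0$ along a subsequence. On $\phi^\perp$, the equation contains an extra bounded multiple of $\phi$, and $|\langle\phi,w^2v\rangle|\le C_k$.

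b) We may assume $s\ge1$, $\kappa>0$ and $\|\Theta^{k+1}v\|=1$. Put $v_u=e^{-uH}v$. By \eqref{e:agmon},
$$\frac d{du}\|wv_u\|^2\le-2\|\Theta^{-1}wv_u\|^2+C_k .$$
Hence $\int_0^s\|\Theta^kv_u\|^2du\le C_ks$. So $\|\Theta^kv_u\|\le C_k$ on a subset of $[0,s]$ of measure at least $s/2$. We now use Nash's argument. By \eqref{e:hardy}, $\cE(v_u)\ge c\kappa\|\Theta^{-1}v_u\|^2$. On the above subset, H\"older's inequality shows that $y(u)=\|v_u\|^2$ satisfies $y'\le-c_k\kappa\,y^{1+1/k}$. Elsewhere $y'\le0$. Integrating gives b). The same proof applies on $\phi^\perp$, which is $H$-invariant.
\end{proof}

\subsection{Existence and uniqueness of $\phi$}

\begin{lemma}\label{l:unique}
Suppose that $Mv=\pm v$ for some $v\ne0$ in an irreducible tempered representation $\pi$. Then $\pi=\pi_0$, the sign is $+$, and $v$ is a multiple of an almost everywhere positive function. In particular, this eigenspace has dimension at most one.
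\end{lemma}

\begin{proof}
Let $\pi=\pi_t$. Then $|v|\le\sigma^{-1}\pi_0(\mu)|v|$ pointwise, and equality holds because $\|\pi_0(\mu)\|\le\sigma$. So $\{v\ne0\}$ is invariant under $\mu$-almost every $g$, up to null sets. Its stabilizer is a closed subgroup, hence is $G$, and $v\neq0$ almost everywhere.

Put $u=v/|v|$. Equality in the triangle inequality gives
$$e^{itb(g,\eta)}u(g^{-1}\eta)=\pm u(\eta)$$
for $\mu$-almost every $g$, with the sign of the eigenvalue. The elements $g$ for which this holds with one sign or the other form a closed subgroup, which must be $G$. As $G$ is connected, the sign is always $+$. Taking $g\in K$ shows that $u$ is constant, and then $t=0$. Two such eigenvectors cannot be orthogonal, which proves the last assertion.

The same argument shows that the eigenspaces of $M$ in $L^2(G)$ for $\pm1$ have dimension at most one. They are invariant under right translations, so they are zero. This excludes the discrete series.
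\end{proof}

\begin{prop}\label{p:ground}
The function $\kappa^-$ is bounded below by a positive constant. So is $\kappa^+$ outside $\{\pi_t:t<t_0\}$, for each $t_0>0$. Moreover Theorem \ref{t:llt} a) holds, and $\phi$ lies in the domain of every $\Theta^k$.
\end{prop}

\begin{proof}
If the Casimir eigenvalue of $\pi$ is large in absolute value, then $\Lambda$ is large on the whole of $\pi$, and \eqref{e:hardy} gives $\kappa^\pm(\pi)=1$. This leaves finitely many discrete series and a compact interval of values of $t$. On this interval $\pi_t(\mu)$ is norm continuous, and the norms $\|\cdot\|_1$ are uniformly equivalent to the usual Sobolev norm on $\PP$. So the vectors given by Lemma \ref{l:kappa} a) stay in a compact subset of $L^2(\PP)$.

Consequently, if $\kappa^\pm$ tends to $0$ along a sequence of representations, then a subsequence converges to a representation containing an eigenvector $Mv=\pm v$, with $v$ in the domain of every $\Theta^k$. In view of Lemma \ref{l:unique}, it only remains to show that $\inf\kappa^+=0$.

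Suppose the contrary. Then \eqref{e:hardy} gives
\begin{equation}\label{e:contra}
\|\omega(\Theta)\Theta^{-1}F\|^2\le C\,\cE^+(F)\qquad(F\in L^2(G)).
\end{equation}
As $M$ preserves positivity, the top of its spectrum is $1$. By Lemma \ref{l:loc}, there is a unit vector $F\ge0$ supported in $B_{3W}$ with $\cE^+(F)\le CW^{-2}$. Fix a smooth $\zeta_1\ge0$ supported in $B_1$ with $\int\zeta_1^2=1$, and put
$$\widetilde F(g)=\Big(\int F(h)^2\zeta_1(g^{-1}h)^2dh\Big)^{1/2}.$$
This is a unit vector, and $\cE^+(\widetilde F)\le\cE^+(F)$ by Cauchy--Schwarz. Its first left invariant derivatives have $L^2$ norm at most $C$. As it is supported in $B_{3W+1}$, we get $\|\Lambda\widetilde F\|\le Ce^{3W}$. So $\|\Pi_{[1,4W]}\widetilde F\|^2\ge\frac12$ for $W$ large. Then \eqref{e:contra} gives $\min_{x\le4W}\omega(x)/x\le C/W$, which is impossible since $\omega\to\infty$.
\end{proof}

\subsection{The principal series near $t=0$}

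We write $M_t$, $H_t$, $\cE_t$ for the objects attached to $\pi_t$, with the sign $+$. Let $\Pi_\phi$ be the orthogonal projection on $\C\phi$. The proof of the next proposition follows the corrector method for reversible Markov chains \cite{KV}.

\begin{prop}\label{p:diff}
There are $c,Q>0$ such that $\kappa^+(\pi_t)\ge ct^2$ for small $t$, and such that for every $\tau>0$ the operators $M_{\tau/\sqrt n}^{\,n}$ converge weakly to $e^{-Q\tau^2}\Pi_\phi$.
\end{prop}

\begin{proof}
\textbf{Step 1: the corrector.} On $G\times\PP$ consider the probability measure
$$d\mm=\sigma^{-1}\phi(\eta)\,\pi_0(g)\phi(\eta)\,d\mu(g)\,d\eta .$$
Its marginal in $\eta$ is $\phi^2d\eta$. The involution $(g,\eta)\mapsto(g^{-1},g^{-1}\eta)$ preserves $\mm$ and changes the sign of $b$. Therefore, for $F\in L^2(\phi^2d\eta)$,
\begin{equation}\label{e:form}
\cE_t(\phi F)=\tfrac12\int\big|e^{itb(g,\eta)}F(g^{-1}\eta)-F(\eta)\big|^2d\mm .
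\end{equation}
Put $\nabla F(g,\eta)=F(g^{-1}\eta)-F(\eta)$, and let
$$f_0=\sigma^{-1}\int b(g,\cdot)\,\pi_0(g)\phi\,d\mu(g).$$
We have $\langle f_0,\phi\rangle=\int b\,d\mm=0$. The operators $b(g,\cdot)\pi_0(g)$, for $g$ in a compact set, are uniformly bounded for $\|\cdot\|_{\pm1}$. So their blocks are $O(e^{-|i-j|})$, and $f_0$ lies in the domain of every $\Theta^k$.

By Lemma \ref{l:kappa} a) and Lemma \ref{l:unique}, the constant $\kappa$ of $\phi^\perp$ is positive. By Lemma \ref{l:kappa} b), the integral $\int_0^\infty e^{-sH_0}f_0\,ds$ converges in $L^2(\PP)$. Write it as $\phi V$, with $V$ real, so that $H_0(\phi V)=f_0$. Put $\tilde b=b+\nabla V$. For real $F$,
$$\int\tilde b\,\nabla F\,d\mm=-2\langle f_0,\phi F\rangle+2\langle H_0(\phi V),\phi F\rangle=0 .$$
Define $Q=\frac12\int\tilde b^2d\mm=\frac12\int b\,\tilde b\,d\mm$. By \eqref{e:form},
\begin{equation}\label{e:upper}
\cE_t(\phi e^{itV})=\tfrac12\int|e^{it\tilde b}-1|^2d\mm\le Qt^2 .
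\end{equation}
If $Q$ were zero, $M_t$ would have a fixed vector for $t>0$, contrary to Lemma \ref{l:unique}. So $Q>0$.

\medskip\noindent\textbf{Step 2: a lower bound.} Let $t\to0$, and let $v_t=\phi F_t$ converge weakly, with $\cE_t(v_t)=O(t^2)$. The limit lies in $\ker H_0$, so it equals $z\phi$ for some $z\in\C$. Since $\tilde b$ is orthogonal to $\nabla F_t$ and $b$ is bounded on the support of $\mm$,
$$\frac1t\int\big(e^{itb}F_t(g^{-1}\eta)-F_t(\eta)\big)\tilde b\,d\mm=\int\frac{e^{itb}-1}t\,F_t(g^{-1}\eta)\,\tilde b\,d\mm\longrightarrow2izQ .$$
By Cauchy--Schwarz and \eqref{e:form},
\begin{equation}\label{e:lower}
\liminf t^{-2}\cE_t(v_t)\ge Q|z|^2 .
\end{equation}
If $\kappa^+(\pi_t)=o(t^2)$ along a sequence, the unit vectors of Lemma \ref{l:kappa} a) have a strongly convergent subsequence, and this contradicts \eqref{e:lower}. The first assertion is proved.

\medskip\noindent\textbf{Step 3: convergence.} For $s>0$ and $f\in L^2(\PP)$,
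$$\langle(s+t^{-2}H_t)^{-1}f,f\rangle=\max_v\big(2\re\langle f,v\rangle-s\|v\|^2-t^{-2}\cE_t(v)\big).$$
The maximizers are bounded and satisfy $\cE_t(v)=O(t^2)$. By \eqref{e:upper} and \eqref{e:lower}, this quantity tends to $|\langle f,\phi\rangle|^2/(s+Q)$ as $t\to0$. So the spectral measure of $f$ for $t^{-2}H_t$ converges vaguely on $[0,\infty)$ to $|\langle f,\phi\rangle|^2\delta_Q$.

Take $t=\tau/\sqrt n$. The functions $\max(1-t^2x,0)^n$ converge uniformly to $e^{-\tau^2x}$ on $[0,\infty)$. The negative spectrum of $M_t$ contributes at most $\langle e^{-nH^-}f,f\rangle$ to $\langle M_t^nf,f\rangle$. For smooth $f$ this tends to $0$, by Lemma \ref{l:kappa} b) and Proposition \ref{p:ground}. The second assertion follows by density and polarization.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:llt}}

As in \cite{Bo}, we conclude with the Plancherel formula. Let $f\in C_c^\infty(G)$. Since $\mu$ is symmetric,
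$$\sigma^{-n}\int f\,d\mu^n=\sigma^{-n}(\mu^n*f)(1)=\int\tr\big(M^n\pi(f)\big)\,d\pi .$$
We have $|M|^n\le e^{-nH^+}+e^{-nH^-}$. Lemma \ref{l:kappa} b) with $k=4$ therefore gives
$$\big|\tr\big(M^n\pi(f)\big)\big|\le C\big(1+n\min(\kappa^+(\pi),\kappa^-(\pi))\big)^{-2}\,\tr|\Lambda\pi(f)| .$$
The last factor is at most $C_f\tr\Lambda^{-4}$. This is locally bounded on the principal series, and its integral is finite because $\int\tr\Lambda^{-4}d\pi=\|\Lambda^{-2}\delta_1\|^2$.

Fix a small $t_0>0$. By Proposition \ref{p:ground}, the representations outside $\{\pi_t:t<t_0\}$ contribute $O(n^{-2})$. In the remaining integral put $t=\tau/\sqrt n$ and multiply by $n^{3/2}$. By Proposition \ref{p:diff}, the integrand is dominated by $C\tau^2(1+\tau^2)^{-2}$. Moreover $\pi_t(f)\to\pi_0(f)$ in trace norm as $t\to0$. Hence
$$\frac{n^{3/2}}{\sigma^n}\int f\,d\mu^n\longrightarrow c_0\Big(\int_0^\infty\tau^2e^{-Q\tau^2}d\tau\Big)\int_Gf(g)\langle\pi_0(g)\phi,\phi\rangle\,dg .$$
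As the measures are positive, this extends to all $f\in C_c(G)$. The function $\langle\pi_0(g)\phi,\phi\rangle$ is continuous, and it is positive because $\phi>0$. \qed

\section{Measures satisfying the gap condition}\label{s:end}

\subsection{Diophantine measures: proof of Theorem \ref{t:dioph}}

For b), suppose that $\sigma=\sigma_\Gamma$. By \eqref{e:free}, the measures $n^{3/2}\sigma^{-n}\mu^n$, for $n$ even, have an atom at $1$ of mass bounded below. So \eqref{LLT} fails.

For a), we run the method of Bourgain and Gamburd \cite{BGa} on the confined walk. We use the following special case of the flattening lemma \cite[Lemma 4.1]{BISG}; see also \cite{BdS}. We write $\mathsf H^{(\rho)}$ for the $\rho$-neighbourhood of a subgroup $\mathsf H$.

\begin{theo}[\cite{BISG}]\label{t:flatten}
There is a symmetric neighbourhood $U\subset B_1$ of $1$ with the following property. For all $\alpha,a>0$ there is $\epsilon>0$ such that, for $R$ large, the following holds. Let $\vartheta$ be a symmetric probability measure on $U$ with $N_R(\vartheta)\ge e^{\alpha R}$. Assume that
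$$\vartheta^2(\mathsf H^{(\rho)})\le e^{\epsilon R}\rho^a$$
for all $\rho\ge e^{-R}$ and all proper closed connected subgroups $\mathsf H$. Then $N_R(\vartheta^2)\le e^{-\epsilon R}N_R(\vartheta)$.
\end{theo}

Let $j\to\infty$, and put $n=R=3j$, $W=\sqrt j$ and $\nu=\nu_{n,7W}$.

\begin{lemma}\label{l:nonconc}
There is $a>0$ such that $\nu\big((\mathsf H^{(\rho)}\cap B_1)x\big)\le e^{o(j)}\rho^a$, uniformly in $x\in G$, in $\rho\ge e^{-R}$ and in the proper closed connected subgroup $\mathsf H$.
\end{lemma}

\begin{proof}
We first recall an escape argument. Let $\Sigma'\subset G$ be symmetric and contain $1$. Among the polynomial functions on $G$ of a given bounded degree, those that vanish on $\Sigma'^{\,l}$ form a decreasing sequence of subspaces. This sequence is constant as soon as two consecutive terms agree. Applying this to each of the four variables in turn, we find an absolute constant $m$ with the following property: if the law $[[y_1,y_2],[y_3,y_4]]=1$ holds on $\Sigma'^{\,m}$, then $\Sigma'$ generates a metabelian group.

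Let $C_1\ge1$ be large, and let $k=\lfloor C_1^{-1}\log(1/\rho)\rfloor\le n$. By \eqref{e:mass} we may assume $k\ge1$. Fix $z\in B_{7W}$. Let $\Sigma$ be the set of $y\in\operatorname{Supp}\mu^k$ with $yz\in(\mathsf H^{(\rho)}\cap B_1)x$. Then $\Sigma'=\Sigma\Sigma^{-1}$ is contained in $\mathsf H^{(C\rho)}\cap B_2$.

The group $\mathsf H$ has dimension at most two, so it is metabelian. Hence a double commutator of elements of $\Sigma'^{\,m}$ lies within $C\rho$ of $1$. It is also a product of at most $32mk$ elements of the support. If $C_1$ is large, the Diophantine condition forces it to be trivial.

So $\Sigma$ lies in a coset of a metabelian, hence amenable, subgroup of $\Gamma_\mu$. The corresponding quasi-regular representation is weakly contained in the regular one, and therefore $\mu^k(\Sigma)\le\sigma_\Gamma^k$. Integrating over $z=g_{n-k}\cdots g_1$ and using \eqref{e:mass}, we obtain
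$$\nu\big((\mathsf H^{(\rho)}\cap B_1)x\big)\le\sigma^{-n}\mu^{n-k}(B_{7W})\,\sigma_\Gamma^k\le Ce^{4W}(\sigma_\Gamma/\sigma)^k .$$
As $\sigma_\Gamma<\sigma$, the lemma follows.
\end{proof}

Let $\epsilon$ be given by Theorem \ref{t:flatten} for $\alpha=\frac1{48}$ and this $a$. Put $l=2^{\lceil2/\epsilon\rceil}$, and choose a symmetric neighbourhood $O$ of $1$ with $O^{2l}\subset U$. Let $|\nu'|\le\nu$ and $J=[j/4,3j]$.

Split $B_{7W}$ into $e^{o(j)}$ pieces, each contained in a right translate of $O$. Restrict $\nu$ and $\nu'$ to one piece and translate back. We get measures $\xi$ and $\xi'$ on $O$ with $|\xi'|\le\xi$, and the translation does not change $\|\Pi_J\lambda(\xi')\|$. If $\xi(G)\le e^{-\epsilon j}$, this norm is at most $e^{-\epsilon j}$.

Otherwise let $\vartheta=\xi*\check\xi/\xi(G)^2$, where $\check\xi$ is the image of $\xi$ under inversion. Each power $\vartheta^{l'}$ with $l'\le l$ is an average of right translates of $\xi/\xi(G)$ and is supported in $U$. By Lemma \ref{l:nonconc}, it gives mass at most $e^{\epsilon R}\rho^a$ to $\mathsf H^{(\rho)}$. We have $N_R(\vartheta)\le Ce^{3R/2}$, and $N_R$ does not increase under right convolution by probability measures. So repeated use of Theorem \ref{t:flatten} gives $N_R(\vartheta^l)\le e^{\alpha R}=e^{j/16}$. By Jensen's inequality and Proposition \ref{p:mix},
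$$\|\Pi_J\lambda(\xi')\|^{2l}\le\big\|\Pi_J\big(\lambda(\xi')\lambda(\xi')^*\big)^l\big\|\le C\,\xi(G)^{2l}\,e^{-j/8+j/16}.$$
Recall that $\xi(G)\le e^{o(j)}$. Summing over the pieces, we get $\|\Pi_J\lambda(\nu')\|\le e^{-\theta j}$ for some fixed $\theta>0$.

Lemma \ref{l:flatgap} now gives $\gamma_\mu(j)\ge1-e^{-\theta/6}-C/j$. In particular $\mu$ satisfies \eqref{G}, and Theorem \ref{t:llt} applies. \qed

\subsection{Generic generators: proof of Theorem \ref{t:generic}}

By Theorem \ref{t:open}, the set of $\mathbf g\in\mathcal D_k$ such that $\mu_{\mathbf g}$ satisfies \eqref{G} is open. By Theorem \ref{t:llt}, it suffices to show that it meets every nonempty connected open set $\mathcal V\subset\mathcal D_k$. Let $\sigma_F$ be the spectral radius of the walk with weights $p_i$ on the free group $F_k$.

Take $\mathbf g\in\mathcal V$. As $\mathbf g$ generates a dense subgroup, some word $w(\mathbf g)$ is elliptic and nontrivial. The function $(\tr w)^2$ is analytic on the connected manifold $G^k$. It equals $4$ at $(1,\dots,1)$ and is less than $4$ at $\mathbf g$. So it is not constant near $\mathbf g$, and there is $\mathbf g'\in\mathcal V$ such that $w(\mathbf g')$ has finite order.

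The kernel of the map $F_k\to G$ defined by $\mathbf g'$ is a nontrivial normal subgroup, hence is not amenable. By Kesten's theorem \cite{Ke}, dividing by such a subgroup strictly increases the spectral radius. Therefore
$$\sigma(\mu_{\mathbf g'})\ge\sigma_\Gamma(\mu_{\mathbf g'})>\sigma_F .$$
By lower semicontinuity, $\sigma>\sigma_F$ on a neighbourhood $\mathcal V'\subset\mathcal V$ of $\mathbf g'$.

The two real embeddings of $\mathbb Q(\sqrt2)$ map $\mathrm{SL}_2(\mathbb Q(\sqrt2))$ onto a dense subgroup of $\mathrm{SL}_2(\R)^2$. So there is $\mathbf g''\in\mathcal V'$, with entries in $\mathbb Q(\sqrt2)$, whose Galois conjugate belongs to the open set of Schottky tuples. This tuple generates a free group freely, so $\sigma_\Gamma(\mu_{\mathbf g''})=\sigma_F<\sigma(\mu_{\mathbf g''})$. It is also Diophantine. By the proof of Theorem \ref{t:dioph} a), $\mu_{\mathbf g''}$ satisfies \eqref{G}. \qed

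\subsection{Small steps: proof of Theorem \ref{t:small}}

Let $\mu_\varepsilon$ be the measure in the statement. It is adapted for small $\varepsilon$, by \cite{BrG}. Let $m=m(\varepsilon)$ be an odd integer with $m\varepsilon^2\to1$ as $\varepsilon\to0$.

By symmetry, $\mu_\varepsilon$ acts as $1+O(\varepsilon^2)$ in each finite dimensional representation of $G$. So every polynomial function on $G$ has bounded integral against $\mu_\varepsilon^m$, and these measures form a bounded family. By the central limit theorem on Lie groups \cite{SV}, $\mu_\varepsilon^m$ converges weakly to the law at time $1$ of the diffusion generated by $\frac1{2k}\sum Y_i^2$. By H\"ormander's theorem this law has a density, so it satisfies \eqref{G} (Example 2).

Apply Theorem \ref{t:open} to the family formed by the measures $\mu_\varepsilon^m$ and their limit. It shows that $\mu_\varepsilon^m$ satisfies \eqref{G} for all small $\varepsilon$, and Theorem \ref{t:llt} ends the proof. \qed

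\end{document}
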